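\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\newcommand{\tU}{\widetilde U}

\title{The stochastic integral is not a function of the paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the stochastic integral of a bounded process is independent of the filtration used to define it. For a given semimartingale, this holds for all integrands if and only if the semimartingale is $\sigma$-locally of finite variation. For Brownian motion the failure is extreme: the integral of one fixed indicator process can be brought uniformly close to any continuous process starting at zero by a choice of filtration. Consequently no map acting on the paths of the integrand and the integrator, measurable or not, represents the It\^o integral. For processes with jumps, two integrals may differ even when the integrator is a square-integrable martingale in both filtrations. We also prove invariance for integrands with paths of Baire class one and, in the Brownian case, for integrands carried by a set of Hausdorff dimension less than $1/2$. Both conditions are sharp.

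\medskip
\noindent\emph{Keywords:} Pathwise integration; It\^o calculus; enlargement of filtration; Brownian motion; Baire class; Hausdorff dimension.
\end{abstract}

The stochastic integral
\begin{equation}\label{eq.int}
(H\cdot X)_t=\int_0^t H_s\,dX_s
\end{equation}
is written as though it were determined by the two paths $H$ and $X$. Its construction also uses a probability measure and a filtration. Pathwise stochastic calculus aims to remove these auxiliary objects.

F\"ollmer \cite{follmer} did so for gradient integrands $H=\nabla f(X)$, at the price of fixing a sequence of partitions, on which the result may depend \cite{freedman,dos}. Cont and Das \cite{contdas} showed that this dependence disappears under a roughness condition on $X$ which Brownian paths satisfy, and Cont \cite{cont} has since given a roughness condition involving no reference partition. For left-continuous integrands with right limits, Bichteler \cite{bichteler} and Karandikar \cite{karandikar} constructed one map on pairs of paths which gives \eqref{eq.int} in every model. Nutz \cite{nutz} reached all predictable integrands under the continuum hypothesis, but his construction takes a third path as input: an increasing process dominating the characteristics of $X$. These results lead to a basic question. Is the whole It\^o integral an intrinsic function of the paths of $H$ and $X$, at least when $X$ is sufficiently rough?

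A positive answer would settle an older problem, studied by Zheng \cite{zheng}, Slud \cite{slud} and Karandikar and Rao \cite{kr}. Suppose that $X$ is a semimartingale, and $H$ is bounded and predictable, in each of two filtrations. Must the two integrals agree? They do if one filtration contains the other. In general their difference is continuous with zero quadratic variation, and it has finite variation when the jumps of $X$ are summable. We refer to \cite{kr} for these facts and for sufficient conditions for equality. To our knowledge the general case has remained open.

We answer both questions in the negative. Our main result (Theorem \ref{thm.main}) is a dichotomy for arbitrary semimartingales. Either $X$ splits along predictable sets into countably many processes of finite variation, so that its integrals are limits of Stieltjes integrals, or the integral of some indicator process depends on the filtration. For Brownian motion we obtain the following (Corollary \ref{cor.bm}).
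\begin{quote}
\emph{There is a random $F_\sigma$ set $B$ of Hausdorff dimension $1/2$, independent of the Brownian motion $X$, with the following property. For every continuous process $Y$ with $Y_0=0$ and every $\varepsilon>0$, there is a filtration in which $X$ is a semimartingale, $\one_B$ is predictable, and}
\[
\sup_{t\le1}\Big|\int_0^t\one_B\,dX-Y_t\Big|\le\varepsilon\qquad a.s.
\]
\end{quote}
This is the analogue for filtrations of the theorem of Davis, Ob\l\'oj and Siorpaes \cite{dos} on partitions. Here, however, no roughness property of typical Brownian paths can restore invariance.

Three further results locate the boundary of the phenomenon. In the presence of jumps it persists when $X$ is a martingale in both filtrations (Theorem \ref{thm.mart}). It never occurs if the paths of $H$ are of Baire class one (Theorem \ref{thm.baire}), nor, for Brownian motion, if $H$ is carried by a set of dimension less than $1/2$ (Theorem \ref{thm.dim}). So the set $B$ is minimal both in the Borel hierarchy and in dimension.

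The proof exploits the fact that one random set can be encoded by two families of random variables carrying very different information. Tsirelson \cite{tsirelson} studied this phenomenon for dense countable sets. One of our encodings is independent of $X$, while the other gives $X$ a singular drift carried by the set. That an enlargement can create a singular drift is known from Pitman's theorem; see \cite{jeulin}. We build the drift from Mandelbrot's percolation martingale \cite{kp}, using the change-of-measure approach to initial enlargement \cite{jacod,fi}.

\medskip
\noindent{\bf Outline.} Section \ref{sec.def} fixes the setting. Section \ref{sec.sigma} discusses semimartingales of $\sigma$-finite variation. Section \ref{sec.constr} constructs the integrand and the filtrations. Section \ref{sec.main} contains the main result and the examples, and Section \ref{sec.inv} the two invariance theorems. Two auxiliary proofs are given in the Appendix.

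\section{Stochastic integrals along a filtration}\label{sec.def}

We work on a complete probability space $(\Omega,\mathcal A,\PP)$, with real-valued processes indexed by $[0,1]$ and identified up to indistinguishability. All filtrations satisfy the usual conditions. If $\xi$ is a family of random variables, $\FF\vee\sigma(\xi)$ denotes the usual augmentation of $(\cF_t\vee\sigma(\xi))_t$. Integrals vanish at time $0$.

\begin{definition}[Admissible filtration, invariant integral]
Let $X$ be a c\`adl\`ag process and $H$ a bounded process. A filtration $\GG$ is \emph{admissible} for $(H,X)$ if $X$ is a $\GG$-semimartingale and $H$ is $\GG$-predictable. We then write $(H\cdot X)^\GG$ for the stochastic integral computed in $\GG$. The integral is \emph{invariant} if it is the same for all admissible filtrations.
\end{definition}

We use freely the standard properties of the integral \cite{js,protter}: associativity, dominated convergence, agreement with the Stieltjes integral when $X$ has finite variation, and stability under absolutely continuous changes of measure. The quadratic variation $[X]$ is a limit in probability of sums of squared increments, so it does not depend on the filtration. By Stricker's theorem, a semimartingale in any filtration is one in its natural filtration.

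\begin{lemma}\label{lem.basic}
\begin{enumerate}
\item[(i)] If $X$ is a semimartingale for $\FF$ and for $\GG$, and $H$ is bounded and predictable for $\FF\cap\GG=(\cF_t\cap\cG_t)_t$, then $(H\cdot X)^\FF=(H\cdot X)^\GG$.
\item[(ii)] Let $\GG^1,\GG^2,\dots$ be admissible for $(H,X)$ and let $(\Omega_i)$ be a countable partition of $\Omega$ into sets of $\mathcal A$. There is an admissible $\GG$ such that $(H\cdot X)^\GG=(H\cdot X)^{\GG^i}$ on $\Omega_i$ for every $i$.
\end{enumerate}
\end{lemma}
The proof is in Appendix \ref{app.basic}.

\section{Semimartingales of $\sigma$-finite variation}\label{sec.sigma}

In this section and the next, $X$ is a semimartingale in its natural filtration $\FF$. The following class is the $\sigma$-localization of the processes of finite variation; see \cite{cr}.

\begin{definition}[$\sigma$-finite variation]
We say that $X$ has \emph{$\sigma$-finite variation} if there are $\FF$-predictable sets $D_n\uparrow\Omega\times[0,1]$ such that each $\one_{D_n}\cdot X$ has paths of finite variation.
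\end{definition}

\begin{example}
Let $(q_n)$ enumerate the rationals of $(0,1]$ and let $(s_n)$ be independent symmetric signs. The martingale $\sum_n n^{-1}s_n\one_{[q_n,1]}$ has infinite variation on every interval, but it has $\sigma$-finite variation: take for $D_n$ the complement of $\{q_i:i>n\}$. A continuous semimartingale has $\sigma$-finite variation only if $[X]=0$, that is, only if it has finite variation.
\end{example}

\begin{proposition}\label{prop.easy}
If $X$ has $\sigma$-finite variation, then $H\cdot X$ is invariant for every bounded $H$.
\end{proposition}
\begin{proof}
An admissible $\GG$ contains $\FF$, so $\one_{D_n}\cdot X$ is the same in $\GG$ as in $\FF$ by Lemma \ref{lem.basic}(i). By dominated convergence, $(H\cdot X)^\GG$ is the limit in probability of the Stieltjes integrals $\int H\,d(\one_{D_n}\cdot X)$, which do not involve $\GG$.
\end{proof}

Every other semimartingale can be given a fixed drift by Girsanov transformations with arbitrarily small jumps. The next proposition supplies these transformations.

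\begin{proposition}\label{prop.scores}
Suppose that $X$ does not have $\sigma$-finite variation, and let $\eta_k>0$ for $k\geq1$. Then $X=X_0+M+R$, where $M$ is a local martingale with bounded jumps, $R$ has finite variation and $M_0=R_0=0$. Moreover, there exist
\begin{itemize}
\item a continuous adapted nondecreasing process $A$ with $A_0=0$, $A_1\le1$ and $\PP(A_1>0)>0$,
\item square-integrable martingales $Z^k$ and constants $C_k\ge1$,
\end{itemize}
such that, for every $k\geq 1$:
\begin{enumerate}
\item[(i)] $[Z^k,M]$ is nondecreasing and has compensator $A$;
\item[(ii)] $d\langle Z^k\rangle\le C_k\,dA$;
\item[(iii)] $|\Delta Z^k|\le\eta_k$, and $\Delta Z^k\,\Delta Z^l=0$ for $l\ne k$.
\end{enumerate}
For a L\'evy process of infinite variation these conclusions hold with $A_t=t$. For standard Brownian motion one may also take $C_k=1$.
\end{proposition}
The proof is in Appendix \ref{app.scores}. A reader interested only in Brownian motion may take $M=Z^k=X$, $R=0$ and $A_t=t$ in what follows.

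\section{Concentrating a drift on a null set}\label{sec.constr}

Set
\[
p_k=2^{-k-1},\qquad \lambda_k=p_1\cdots p_k,\qquad \eta_k=\lambda_k/4,
\]
and let $M,R,A,Z^k,C_k$ be as in Proposition \ref{prop.scores}. Choose powers of two $1>\delta_1>\delta_2>\cdots$ such that
\begin{equation}\label{eq.delta}
C_k\,\delta_k\le 4^{-k}\lambda_k^2 .
\end{equation}
Let $\cD_k$ be the partition of $(0,1]$ into the intervals $(i\delta_k,(i+1)\delta_k]$, which we call the \emph{cells of generation $k$}. Write $I_k(u)$ for the cell of $\cD_k$ containing $u$.

\subsection{The integrand}

Attach to every cell $I$ a \emph{label} $U_I$. The labels are independent, uniform on $[0,1]$ and independent of $\cF_1$. Define
\begin{equation}\label{eq.B}
B=\Big\{u\in(0,1]:\ \sup_{k\ge1}\frac{U_{I_k(u)}}{p_k}<\infty\Big\},\qquad H_t=\one_B(A_t).
\end{equation}
The point of this definition is that \emph{$B$ does not change if every label is multiplied by a factor in $[1/2,2]$}. The factors may depend on $X$ in any way.

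\begin{lemma}\label{lem.B}
\begin{enumerate}
\item[(i)] $\int_0^1H\,d\mu=0$ a.s.\ for every $\cF_1$-measurable finite random measure $\mu$ on $[0,1]$.
\item[(ii)] $B$ is a.s.\ a countable union of compact sets.
\item[(iii)] If $\delta_k=4^{-k}\lambda_k^2$ for all $k$, then $\dim B\le1/2$ a.s., where $\dim$ denotes Hausdorff dimension.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $B=\bigcup_{c\in\mathbb N}B_c$, where $B_c=\{u:U_{I_k(u)}\le cp_k\text{ for all }k\}$. Since $p_k\to0$, we have $\PP(u\in B)=0$ for each $u$. Independence and Fubini's theorem give (i).

A given point lies in the closure of at most two cells of generation $k$, so it lies in $\overline{B_c}$ with probability at most $2cp_k$ for every $k$. Hence $\overline{B_c}$ a.s.\ contains no dyadic rational. Any other point of $\overline{B_c}$ is interior to all its cells and therefore belongs to $B_c$. This proves (ii).

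In case (iii), the expected number of cells of $\cD_k$ meeting $B_c$ is at most $c^k\lambda_k/\delta_k=(2c)^k\delta_k^{-1/2}$. As $\delta_k\le2^{-k^2}$, we have $\sum_k(2c)^k\delta_k^{s-1/2}<\infty$ for $s>1/2$. So $B_c$ has zero $s$-dimensional measure a.s.
\end{proof}

The filtration $\FF\vee\sigma(U)$ is admissible for $(H,X)$, and $M$ remains a local martingale in it. Lemma \ref{lem.B}(i), applied to $d[M]+|dR|$, gives
\begin{equation}\label{eq.zero}
(H\cdot X)^{\FF\vee\sigma(U)}=0 .
\end{equation}

\subsection{The filtrations}

\begin{proposition}\label{prop.key}
Let $m\ge1$ and let $f:(0,1]\to\mathbb R$ be constant on each cell of $\cD_m$, with $|f|\le1/\lambda_m$. There are a filtration $\GG$, admissible for $(H,X)$, and a random continuous function $v$ on $[0,1]$ such that
\[
(H\cdot X)^\GG_t=v(A_t),\qquad \EE\sup_{u\le1}\Big|v(u)-\int_0^uf(w)\,dw\Big|\le2^{1-m}.
\]
\end{proposition}

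We shall perturb the labels one generation at a time. At generation $k$, each cell is retained with probability $p_k$, with a slight bias depending on the increment of $Z^k$ over it. Revealing the outcome moves the drift from the discarded cells to the retained ones. The total variation of the drift stays bounded in mean, and the drift ends up on $B$.

\begin{proof}
\emph{Step 1: the induction.} We construct new labels $\tU_I$, starting from $\tU_I=U_I$ in generations at most $m$. For $k\ge m$, let $\GG^k$ be $\FF$ enlarged by the new labels of generations at most $k$, and put
\[
\rho_k(u)=f(u)\prod_{m<j\le k}\frac{\one\{\tU_{I_j(u)}\le p_j\}}{p_j},\qquad v_k(u)=\int_0^u\rho_k(w)\,dw .
\]
The function $\rho_k$ is constant on the cells of $\cD_k$, and $|\rho_k|\le1/\lambda_k$. We maintain three properties.
\begin{enumerate}
\item[(a)] The new labels of generations at most $k$ are independent and uniform, and satisfy $U_I/2\le\tU_I\le2U_I$. They are measurable with respect to $\cF_1$ and the old labels of generations at most $k$.
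\item[(b)] $M-V^k$ is a $\GG^k$-local martingale, where
\[
V^k_t=v_k(A_t)-v_m(A_t)+\sum_{m<j\le k}\int_0^te_j\,dA
\]
and $e_j$ is a $\GG^j$-predictable process with $\EE\int_0^1|e_j|\,dA\le24\cdot2^{-j}\|f\|_{L^1}$.
\item[(c)] For $l>k$, $Z^l$ is the sum of a $\GG^k$-local martingale and a continuous process of finite variation. The processes $[Z^l]$ and $[Z^l,M]$ have the same compensators in $\GG^k$ as in $\FF$.
\end{enumerate}
These hold for $k=m$, because $\GG^m$ is an independent enlargement of $\FF$. Note that (a) implies
\begin{equation}\label{eq.mass}
\EE|\rho_k(u)|=|f(u)| .
\end{equation}
Assume (a)--(c) for $k-1$, and write $p=p_k\le 1/4$.

\smallskip
\emph{Step 2: the labels of generation $k$.} Let $Z$ be the $\GG^{k-1}$-local martingale part of $Z^k$. By (c), it has the same jumps as $Z^k$, and in $\GG^{k-1}$
\begin{equation}\label{eq.brackets}
d\langle Z\rangle\le C_k\,dA,\qquad \langle Z,M-V^{k-1}\rangle=A .
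\end{equation}
For $I\in\cD_k$, let $\rho_{k-1}(I)$ be the value of $\rho_{k-1}$ on $I$ and set
\[
\kappa_I=\frac{1-p}{p}\,\rho_{k-1}(I).
\]
This variable is $\cG^{k-1}_0$-measurable and $|\kappa_I|\le1/\lambda_k$. Let $S^I$ be the martingale $\kappa_I\int\one_{\{A\in I\}}\,dZ$, stopped at the first time $\sigma_I$ at which its absolute value is at least $1/4$ (with $\inf\emptyset=\infty$). Its jumps are at most $\eta_k/\lambda_k=1/4$ in size, so $|S^I|\le1/2$. Put $S^I_*=\sup_t|S^I_t|$. Since $\int\one_{\{A\in I\}}\,dA\le\delta_k$, Doob's inequality, \eqref{eq.brackets} and \eqref{eq.delta} give
\begin{equation}\label{eq.doob}
\EE\big[S^I_*\,\big|\,\cG_0^{k-1}\big]\le2\big(C_k\delta_k/\lambda_k^2\big)^{1/2}\le2^{1-k}.
\end{equation}

Let $q_I=p(1+S^I_1)\in[p/2,3p/2]$. Let $g_I$ be the increasing bijection of $[0,1]$ which sends $q_I$ to $p$ and is affine on $[0,q_I]$ and on $[q_I,1]$. Define
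\[
\tU_I=g_I(U_I).
\]
Both slopes of $g_I$ lie in $[1/2,2]$, so $U_I/2\le\tU_I\le2U_I$.

By (a), the old labels of generation $k$ are independent of $\cG^{k-1}_1$. Hence the conditional density of $(\tU_I)_{I\in\cD_k}$ given $\cG^{k-1}_1$ is $\Lambda_1$, where for $x\in[0,1]^{\cD_k}$
\[
\Lambda_t(x)=\prod_{I\in\cD_k}\big(1+\zeta(x_I)S^I_t\big),\qquad
\zeta=\one_{[0,p]}-\frac{p}{1-p}\one_{(p,1]} .
\]
The $S^I$ are integrals over disjoint predictable sets, so $[S^I,S^{I'}]=0$ for $I\ne I'$. Thus $\Lambda(x)$ is a $\GG^{k-1}$-martingale, bounded and bounded away from zero, with $\Lambda_0(x)=1$. In particular, the new labels of generation $k$ are independent, uniform and independent of $\cG_0^{k-1}$. This proves (a).

\smallskip
\emph{Step 3: the change of drift.} Write $\zeta_I=\zeta(\tU_I)$, and from now on let $\Lambda_t$ denote $\Lambda_t(x)$ evaluated at the new labels. The probability $\PP^\circ=\Lambda_1^{-1}\cdot\PP$ agrees with $\PP$ on $\cG_1^{k-1}$ and makes $(\tU_I)_{I\in\cD_k}$ independent of $\cG_1^{k-1}$. Under $\PP^\circ$, therefore, $\GG^{k-1}$-local martingales remain local martingales in $\GG^k$, and $\Lambda$ is the density process of $\PP$ in $\GG^k$.

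Let $N$ be a $\GG^{k-1}$-local martingale with bounded jumps. Girsanov's theorem \cite[Theorem III.3.11]{js} shows that
\begin{equation}\label{eq.girsanov}
N-\int\frac{d\langle N,\Lambda\rangle}{\Lambda_-}=N-\int\gamma\,d\langle N,Z\rangle,
\qquad
\gamma_t=\sum_{I\in\cD_k}\frac{\zeta_I\kappa_I\,\one_{\{A_t\in I,\ t\le\sigma_I\}}}{1+\zeta_IS^I_{t-}},
\end{equation}
is a $(\PP,\GG^k)$-local martingale.

The bracket $\langle N,Z\rangle$ is continuous because $\langle Z\rangle$ is. This gives the first assertion of (c). For the second, let $N$ be $[Z^l]$ or $[Z^l,M]$ minus its compensator, with $l>k$. Then $N$ has finite variation and jumps only when $Z^l$ does. By Proposition \ref{prop.scores}(iii) we have $[N,Z]=0$, so $N$ remains a local martingale in $\GG^k$. This proves (c).

Now take $N=M-V^{k-1}$. By \eqref{eq.brackets}, the drift in \eqref{eq.girsanov} is $\int\gamma\,dA$. The choice of $\kappa_I$ gives
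\[
\zeta_I\kappa_I=\rho_k(I)-\rho_{k-1}(I).
\]
So $M-V^k$ is a $\GG^k$-local martingale if we set $e_k=\gamma-\zeta_I\kappa_I$ on $\{A\in I\}$. On this set,
\[
|e_k|\le4\,|\zeta_I\kappa_I|\,S^I_* .
\]
Indeed, up to time $\sigma_I$ we use $|(1+y)^{-1}-1|\le2|y|$ for $|y|\le1/2$, and after $\sigma_I$ we use $S^I_*\ge1/4$. Moreover,
\[
\EE\big[|\zeta_I|\,\big|\,\cG_1^{k-1}\big]=q_I+(1-q_I)\frac p{1-p}\le3p,\qquad p\,|\kappa_I|\le|\rho_{k-1}(I)| .
\]
Conditioning first on $\cG_1^{k-1}$ and then on $\cG_0^{k-1}$, and using \eqref{eq.doob} and \eqref{eq.mass}, we obtain
\[
\EE\int_0^1|e_k|\,dA\le12\,\delta_k\sum_{I\in\cD_k}\EE\big[|\rho_{k-1}(I)|\,S^I_*\big]\le24\cdot2^{-k}\|f\|_{L^1}.
\]
This proves (b) and completes the induction.

\smallskip
\emph{Step 4: passage to the limit.} Given the new labels of earlier generations, the increments of $v_k-v_{k-1}$ over the cells of $\cD_k$ are independent, centered and bounded by $\delta_k/\lambda_k$. This function is affine on each cell, so Doob's inequality gives
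\[
\EE\|v_k-v_{k-1}\|_\infty\le2\big(\delta_k/\lambda_k^2\big)^{1/2}\le2^{1-k}.
\]
Hence $v_k$ converges uniformly, a.s.\ and in $L^1$, to a continuous function $v$ with $\EE\|v-v_m\|_\infty\le2^{1-m}$. By \eqref{eq.mass} and Fatou's lemma, the expected total variation of $v$ is at most $\|f\|_{L^1}$. The series $e=\sum_{j>m}e_j$ converges in $L^1(\PP\otimes dA)$. Thus $\EE\|V^k-V\|_\infty\to0$, where
\begin{equation}\label{eq.V}
V_t=v(A_t)+\int_0^t\big(e_s-f(A_s)\big)\,dA_s
\end{equation}
is continuous and has finite variation.

Let $\GG=\FF\vee\sigma(\tU)$, and let $\tau$ be an $\FF$-stopping time such that $M^\tau$ is bounded. The process $(M-V^k)^\tau$ is dominated by an integrable variable, so it is a $\GG^k$-martingale. Letting $k\to\infty$, we find that the increment of $(M-V)^\tau$ over $[s,t]$ has zero mean on every event of $\bigcup_j\cG^j_s$. By the monotone class theorem and right-continuity, $(M-V)^\tau$ is a $\GG$-martingale. Since $M$ is locally bounded,
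\begin{equation}\label{eq.dec}
X=X_0+(M-V)+V+R
\end{equation}
is a semimartingale decomposition in $\GG$.

\smallskip
\emph{Step 5: the integral.} By (a), replacing $U$ by $\tU$ in \eqref{eq.B} does not change $B$. So $B$ is measurable for the product of $\cG_0$ and the Borel $\sigma$-field, and $H$ is $\GG$-predictable. Hence $\GG$ is admissible.

By Lemma \ref{lem.B}(i), $H$ vanishes almost everywhere for $d[M]+|dR|+dA$. The local martingale $H\cdot(M-V)$ has quadratic variation $\int H\,d[M]=0$, so it vanishes. From \eqref{eq.V} and \eqref{eq.dec} we are left with
\[
(H\cdot X)^\GG_t=\int_0^t\one_B(A_s)\,d\big(v(A_s)\big)=\int_0^{A_t}\one_B\,dv .
\]
For $j>m$, the function $v$ is constant on every cell $I\in\cD_j$ with $\tU_I>p_j$, because each $v_k$ with $k\ge j$ is. Therefore $|dv|$-almost every $u$ satisfies $\tU_{I_j(u)}\le p_j$ for all $j>m$, and so belongs to $B$. The last integral thus equals $v(A_t)$.
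\end{proof}

\section{Dependence of the integral on the filtration}\label{sec.main}

\subsection{Main result}

Let $C_0$ be the space of continuous functions on $[0,1]$ vanishing at $0$, with the uniform norm.

\begin{theorem}\label{thm.main}
Let $X$ be a semimartingale on a probability space which also carries a uniform random variable independent of $X$. The following are equivalent:
\begin{enumerate}
\item[(i)] $X$ has $\sigma$-finite variation;
\item[(ii)] $H\cdot X$ is invariant for every bounded process $H$.
\end{enumerate}
If these conditions fail, there are a continuous nondecreasing process $A$ with values in $[0,1]$, $A_0=0$ and $\PP(A_1>0)>0$, and a process $H$ whose paths are indicators of $F_\sigma$ sets, such that:
\begin{enumerate}
\item[(a)] $H\cdot X=0$ in an independent enlargement of the natural filtration of $X$;
\item[(b)] for every random element $y$ of $C_0$ and every $\varepsilon>0$, there is an admissible filtration $\GG$ with
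\[
\sup_{t\le1}\big|(H\cdot X)^\GG_t-y(A_t)\big|\le\varepsilon\qquad a.s.
\]
\end{enumerate}
For a continuous semimartingale or a L\'evy process, (ii) holds if and only if the paths have finite variation. For a L\'evy process of infinite variation one may take $A_t=t$.
\end{theorem}

\begin{proof}
Proposition \ref{prop.easy} shows that (i) implies (ii). Suppose that (i) fails. Generate the labels from the independent uniform variable, and define $A$ and $H$ as in Section \ref{sec.constr}. The paths of $H$ are indicators of $F_\sigma$ sets, by Lemma \ref{lem.B}(ii) and the continuity of $A$. Assertion (a) is \eqref{eq.zero}.

Let $f$ be a left-continuous step function with rational values and dyadic breakpoints. Proposition \ref{prop.key} applies to $f$ for all large $m$. The resulting functions $v^{f,m}$ converge uniformly a.s.\ to $\int_0^\cdot f$, because $\sum_m2^{1-m}<\infty$. These primitives are dense in $C_0$. We have therefore obtained countably many admissible filtrations $\GG^i$, with $(H\cdot X)^{\GG^i}=v^i(A)$, such that the sequence $(v^i)$ is a.s.\ dense in $C_0$.

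Let $\Omega_i$ be the event that $i$ is the first index with $\|v^i-y\|_\infty\le\varepsilon$. These events partition $\Omega$ up to a null set, and Lemma \ref{lem.basic}(ii) gives (b). Taking $y(u)=u$ and $\varepsilon$ such that $\PP(A_1>\varepsilon)>0$, we see from (a) and (b) that (ii) fails.

The last assertions follow from the Example in Section \ref{sec.sigma} and the L\'evy case of Proposition \ref{prop.scores}.
\end{proof}

\subsection{Brownian motion and pathwise integration}

\begin{corollary}\label{cor.bm}
Let $X$ be a Brownian motion on a space as in Theorem \ref{thm.main}. There is a random $F_\sigma$ set $B$, constructed independently of $X$, with $\dim B=1/2$ a.s.\ and the following property. For every continuous process $Y$ with $Y_0=0$ and every $\varepsilon>0$, some admissible filtration $\GG$ satisfies
\[
\|(\one_B\cdot X)^\GG-Y\|_\infty\le\varepsilon\qquad a.s.
\]
\end{corollary}
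\begin{proof}
Take $A_t=t$, $C_k=1$ and $\delta_k=4^{-k}\lambda_k^2$. In view of Theorem \ref{thm.main} and Lemma \ref{lem.B}, only $\dim B\ge1/2$ remains to be shown. Choosing $Y_t=t$ and $\varepsilon=1/2$ gives an integral which differs a.s.\ from the one in \eqref{eq.zero}. By Theorem \ref{thm.dim} below, the event $\{\dim B<1/2\}$ is null.
\end{proof}

Exact equality with an arbitrary $Y$ is impossible. In any admissible filtration, $\one_B\cdot X$ is a continuous semimartingale with zero quadratic variation, so it has finite variation.

\begin{corollary}[There is no pathwise It\^o integral]\label{cor.nomap}
There is no map $\Phi$ on pairs of paths, measurable or not, such that
\[
\Phi\big(H(\omega),X(\omega)\big)=(H\cdot X)_1(\omega)\qquad\text{for almost every }\omega
\]
whenever $X$ is a continuous semimartingale and $H$ a bounded predictable process on a filtered probability space. This remains true if $X$ is required to have the law of Brownian motion and $H$ to take values in $\{0,1\}$.
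\end{corollary}
\begin{proof}
For the pair in Corollary \ref{cor.bm}, $\Phi(\one_B,X)$ would be a.s.\ equal to $0$ and a.s.\ at least $1/2$.
\end{proof}

\begin{remark}
The same example excludes any sequence of Riemann sums, or other approximations, computed from the two paths and converging in probability to the integral in every model. Its integrator has every almost-sure property of Brownian paths, including the roughness properties proved in \cite{contdas,cont}. It also shows that the dominating process cannot be eliminated from the path-by-path construction of \cite{nutz}.
\end{remark}

\subsection{Martingale integrators}

If $X$ is a \emph{continuous} local martingale in both filtrations, the two integrals agree. To see this, average as in \cite{nutz}: $H$ coincides $d[X]$-almost everywhere with the upper limit of its $d[X]$-averages over $(t-1/n,t]$, and Lemma \ref{lem.basic}(i) applies to that limit. With jumps, the martingale property no longer suffices. The mechanism is the rearrangement of a conditionally convergent sum of jumps.

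\begin{theorem}\label{thm.mart}
There are a symmetric L\'evy process $X$ with bounded jumps, a $\{0,1\}$-valued process $H$ and admissible filtrations $\FF$, $\GG$ such that $X$ is a square-integrable martingale in both, and
\[
(H\cdot X)^\FF_t-(H\cdot X)^\GG_t=\int_0^tS_u\,du
\]
for a process $S$ with values in $\{-1,1\}$.
\end{theorem}
\begin{proof}
Let $P^n,\bar P^n$ $(n\ge0)$ and $Q^n,\bar Q^n$ $(n\ge1)$ be independent Poisson processes, those with index $n$ having rate $2^n$. Let $(s_i)_{i\ge0}$ be independent symmetric signs, independent of these processes. Put $S_t=s_i$ when $(P^0+\bar P^0)_{t-}=i$. Define
\[
Y^m=\int S\,d\Big(P^0+\sum_{n=1}^m2^{-n}(P^n-Q^n)\Big),
\]
and define $\bar Y^m$ in the same way from the barred processes, with the same $S$. Let $H$ be the indicator of the set of jump times of the unbarred processes.

\emph{The filtration $\FF$.} Reveal at time $0$ the paths of $P^0$, $\bar P^0$, $P^n+Q^n$ and $\bar P^n+\bar Q^n$ for $n\ge1$. Reveal the sign of each jump of the processes $Y^m,\bar Y^m$ when it occurs. Then $H$ is predictable.

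Given the initial information, the signs are independent and symmetric. Indeed, the jumps of $P^0+\bar P^0$ carry distinct $s_i$, and every other jump carries a fair sign of its own. Hence $Y^m$ and $\bar Y^m$ are $\FF$-martingales. Since $\sum_n4^{-n}2^{n}<\infty$, they converge in $L^2$ to martingales $Y$ and $\bar Y$, which are independent symmetric L\'evy processes with jumps bounded by $1$. Set $X=Y-\bar Y$. As Stieltjes integrals, $H\cdot Y^m=Y^m$ and $H\cdot\bar Y^m=0$. The It\^o isometry gives
\[
(H\cdot X)^\FF=Y .
\]

\emph{The filtration $\GG$.} Reveal at time $0$ the signs $(s_i)$ and the paths of $P^n+Q^{n+1}$ and $\bar P^n+\bar Q^{n+1}$ for $n\ge0$. Reveal the individual Poisson processes as time passes. Then $H$ and $S$ are predictable.

Given the initial information, each jump of $P^n+Q^{n+1}$ belongs to $P^n$ with probability $1/3$, independently of the others. So the processes $2^{-n}P^n-2^{-n-1}Q^{n+1}$ are orthogonal $\GG$-martingales, with summable second moments. Consequently the $\GG$-martingales
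\[
L^m=\int S\,d\sum_{n=0}^m\big(2^{-n}P^n-2^{-n-1}Q^{n+1}\big)=Y^m-2^{-m-1}\int S\,dQ^{m+1}
\]
converge in $L^2$. Put $D_t=\int_0^tS_u\,du$. As $S$ is independent of $Q^{m+1}$, the variable $2^{-m-1}\int_0^tS\,dQ^{m+1}-D_t$ has second moment $2^{-m-1}t$. Hence $L^m\to Y-D$.

In the same way $\bar L^m\to\bar Y-D$. Thus $X=(Y-D)-(\bar Y-D)$ is a square-integrable $\GG$-martingale. Since $H\cdot L^m=L^m$ and $H\cdot\bar L^m=0$, the It\^o isometry now gives $(H\cdot X)^\GG=Y-D$.
\end{proof}

\section{Invariant integrands}\label{sec.inv}

We now give conditions on the paths of $H$ which guarantee invariance.

\subsection{Integrands of Baire class one}

A function is of \emph{Baire class one} if it is a pointwise limit of continuous functions. Examples are regulated functions, semicontinuous functions, and indicators of sets which are both $F_\sigma$ and $G_\delta$. By Baire's theorem \cite[Section 24]{kechris}, the restriction of such a function to a nonempty closed set has a point of continuity. The approximating functions below are not assumed to be adapted.

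\begin{theorem}\label{thm.baire}
If almost every path of the bounded process $H$ is of Baire class one, then $H\cdot X$ is invariant for every semimartingale $X$.
\end{theorem}

By Theorem \ref{thm.main}, the conclusion fails for indicators of $F_\sigma$ sets. Passing to $1-H$, it also fails for indicators of $G_\delta$ sets.

\begin{proof}
Let $\FF,\GG$ be admissible and put $\HH=\FF\cap\GG$. We may assume $|H|\le1$. We work on the time axis $(0,\infty)$, with $H=0$ and with $X$ and the filtrations constant after time $1$.

Let $\cJ$ be the set of bounded processes $J$, predictable for both filtrations, such that $(J\cdot X')^\FF=(J\cdot X')^\GG$ for \emph{every} $X'$ which is a semimartingale for both. This is a vector space, closed under bounded pointwise limits. It is closed under products by associativity, since $J\cdot X'$ is again a semimartingale for both filtrations. It contains the bounded $\HH$-predictable processes, by Lemma \ref{lem.basic}(i).

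The space $\cJ$ also contains every bounded $J$, predictable for both filtrations, each path of which is nonzero at no more than one time. Indeed, $\{J\ne0\}$ is then the graph of a time $\tau$ which is predictable in both, and both integrals equal $J_\tau\Delta X'_\tau\one_{[\tau,\infty)}$.

\smallskip
\emph{Step 1: good sets.} Fix $\varepsilon>0$. Call an $\HH$-predictable set $E$ \emph{good} if some $J\in\cJ$ with $|J|\le1$ satisfies $|H-J|\le\varepsilon$ on $E$. Every $\HH$-predictable subset of a good set is good. A countable union of good sets is good: make the sets $E_n$ disjoint and use $\sum_n\one_{E_n}J_n$.

For an $\HH$-predictable set $E$ to be good, it suffices that some $\HH$-predictable $J$ with $|J|\le1$ satisfy $|H-J|\le\varepsilon$ at all but at most one point of each section of $E$. To see this, add to $J$ the process $(H-J)\one_{E\cap\{|H-J|>\varepsilon\}}$, which belongs to $\cJ$.

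\smallskip
\emph{Step 2: a minimal exceptional set.} Let $K$ be an $\HH$-optional set whose sections are closed in $(0,\infty)$. For rational $r\ge0$, let $d_r=\inf(K\cap(r,\infty))$, which is an $\HH$-stopping time. Let $K^-\subset K$ be the set of points which are limits of strictly increasing sequences in $K$. Its complement is $\bigcup_r(r,d_r]$, so $K^-$ is $\HH$-predictable. Call $K$ \emph{exceptional} if the complement of $K^-$ is good. The whole space is exceptional.

If $K_1,K_2,\dots$ are exceptional, then so is $K=\bigcap_nK_n$. Indeed, the part of $(r,d_r]$ outside $\bigcap_nK_n^-$ is good. The remaining part is $\HH$-predictable and contained in the graph of $d_r$, so it is good by Step 1.

Let $(O_i)$ enumerate the open intervals with rational endpoints. Taking the intersection of a minimizing sequence, we find an exceptional $K$ which minimizes
\[
\sum_i2^{-i}\,\PP(K\cap O_i\ne\emptyset).
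\]
A closed set is determined by the intervals $O_i$ it meets. Hence every exceptional subset of $K$ is indistinguishable from $K$.

\smallskip
\emph{Step 3: this set is empty.} Fix a rational $r\ge0$, and put
\[
J^+_t=\sup\{H_s:s\in K\cap(r,t)\},\qquad J^-_t=\inf\{H_s:s\in K\cap(r,t)\},
\]
with $\sup\emptyset=-1$ and $\inf\emptyset=1$. These processes are left-continuous. By the measurable projection theorem they are adapted to $\FF$ and to $\GG$, so they are $\HH$-predictable. Thus
\[
\tau_r=\inf\{t>r:J^+_t-J^-_t>\varepsilon\}
\]
is an $\HH$-stopping time.

On $K^-\cap(r,\tau_r)$ we have $|H-J^+|\le\varepsilon$, so $K^-\cap(r,\tau_r]$ is good by Step 1. The optional set $K'=K\setminus(r,\tau_r)$ has closed sections, and $(K')^-\supset K^-\setminus(r,\tau_r]$. Hence $K'$ is exceptional. By minimality, almost surely $K\cap(r,\tau_r)=\emptyset$ for all rational $r\ge0$.

Suppose that a section of $K$ is nonempty. By Baire's theorem, the restriction of $H$ to it has a point of continuity $t$. Then $t\in(r,\tau_r)$ for rational $r<t$ close enough to $t$. It follows that almost every section of $K$ is empty.

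Thus the whole space is good, for every $\varepsilon>0$. So $H$ is a uniform limit of elements of $\cJ$, and $H\in\cJ$.
\end{proof}

\subsection{Integrands carried by small sets}

\begin{theorem}\label{thm.dim}
Let $X$ be a continuous semimartingale such that $[X]$ has Lipschitz paths, and let $\FF,\GG$ be admissible for $(H,X)$. Then $(H\cdot X)^\FF=(H\cdot X)^\GG$ for almost every $\omega$ such that
\[
\dim\{t:H_t(\omega)\ne0\}<1/2 .
\]
\end{theorem}

By Corollary \ref{cor.bm}, the inequality must be strict.

\begin{proof}
Write $X=X_0+N+V$ in either filtration, with $N$ a continuous local martingale and $V$ continuous of finite variation. Since $[N]=[X]$ is Lipschitz, the Dambis--Dubins--Schwarz theorem shows that $N$ is $\alpha$-H\"older for every $\alpha<1/2$. The set
\[
\Theta=\Big\{t>0:\ \limsup_{h\downarrow0}h^{-\alpha}|X_t-X_{t-h}|=\infty\ \text{ for some rational }\alpha\in(0,1/2)\Big\}
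\]
is predictable for the natural filtration of $X$. It is Lebesgue-null, because $V$ is differentiable almost everywhere. So $\one_\Theta\cdot X$ has finite variation, and it is the same process in both filtrations by Lemma \ref{lem.basic}(i). Hence $(H\one_\Theta)\cdot X$ is the same Stieltjes integral in both.

It remains to show that $(H\one_{\Theta^c})\cdot X$ vanishes on almost every path for which $E=\{H\ne0\}\setminus\Theta$ has dimension less than $1/2$. On such paths $E$ is Lebesgue-null, so the martingale part has zero quadratic variation and vanishes.

For the other part, choose a rational $\alpha\in(\dim E,1/2)$. By the definition of $\Theta$ and the regularity of $N$, the set $E$ is the union of the Borel sets
\[
E_n=\{t\in E:\ |V_t-V_s|\le n(t-s)^\alpha\text{ for all }s<t\}.
\]
The restriction of $V$ to $E_n$ is $\alpha$-H\"older, and $E_n$ has zero $\alpha$-dimensional measure. So $V(E_n)$ is Lebesgue-null. Banach's indicatrix formula \cite[Section 2.10]{federer} now gives
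\[
|dV|(E_n)=\int_{\mathbb R}\#\{t\in E_n:V_t=y\}\,dy=0 .
\]
Hence $|dV|(E)=0$, and the finite variation part vanishes too.
\end{proof}

\appendix
\section{Technical proofs}

\subsection{Proof of Lemma \ref{lem.basic}}\label{app.basic}

(i) The integrals agree for elementary $\FF\cap\GG$-predictable processes. Dominated convergence and the monotone class theorem give the general case.

(ii) Let $\cG_t$ consist of the sets $E\in\mathcal A$ such that, for each $i$, $E\cap\Omega_i=E_i\cap\Omega_i$ for some $E_i\in\cG^i_t$. This filtration satisfies the usual conditions. The process $X$ is adapted to it, and $H=\sum_iH\one_{\Omega_i}$ is predictable.

If $\PP(\Omega_i)>0$, put $\PP_i=\PP(\cdot\mid\Omega_i)$. The filtrations $\GG$ and $\GG^i$ have the same $\PP_i$-completion. Since $\PP_i\ll\PP$, the process $X$ is a $(\PP_i,\GG)$-semimartingale, and the integral of $H$ under $\PP_i$ is $(H\cdot X)^{\GG^i}$. A countable convex combination of semimartingale measures is a semimartingale measure \cite[Section II.2]{protter}, so $X$ is a $(\PP,\GG)$-semimartingale. Using $\PP_i\ll\PP$ once more identifies $(H\cdot X)^\GG$ on $\Omega_i$. \qed

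\subsection{Proof of Proposition \ref{prop.scores}}\label{app.scores}

We use the notation of \cite[Chapter II]{js}. Let $\mu$ be the jump measure of $X$, $\nu$ its compensator and $X^c$ the continuous local martingale part. The canonical representation gives $X=X_0+M+R$, with $R$ of finite variation and
\[
M=X^c+\big(z\one_{\{|z|\le1\}}\big)*(\mu-\nu),\qquad|\Delta M|\le2 .
\]

\emph{Case 1: $X^c\ne0$.} Take $A=\langle X^c\rangle\wedge1$ and $C_k=1$, and let every $Z^k$ be $X^c$ stopped when $\langle X^c\rangle$ reaches $1$. Properties (i)--(iii) are immediate.

\emph{Case 2: $X^c=0$.} The set $J=\{t:\nu(\{t\}\times\mathbb R)>0\}$ is the union of the graphs of a sequence of predictable times $T_n$. The process $A^0=(\one_{J^c}(z^2\wedge1))*\nu$ is continuous, and we may write
\[
\one_{J^c}\,\nu(dt,dz)=F_t(dz)\,dA^0_t .
\]
Here $F$ is a predictable kernel which vanishes on $J$ and satisfies $\int(z^2\wedge1)F_t(dz)\le1$. Put
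\[
a_t=\int_{|z|\le1}|z|\,F_t(dz),\qquad \Gamma_0=\{a=\infty\}.
\]

Suppose that $\Gamma_0$ is $\PP\otimes dA^0$-null. Let $D_n$ be the union of $\Gamma_0$, of $J^c\cap\{a\le n\}$ and of the graphs of $T_1,\dots,T_n$. These sets increase to $\Omega\times[0,1]$, and
\[
\big(\one_{D_n\setminus J}\,|z|\one_{\{|z|\le1\}}\big)*\nu\le nA^0 .
\]
So $\one_{D_n}\cdot M$, and hence $\one_{D_n}\cdot X$, has finite variation. This contradicts the hypothesis. Thus $A'=\one_{\Gamma_0}\cdot A^0$ is not identically zero.

On $\Gamma_0$ set $b_0=1$. Recursively, let $b_k$ be the largest number of the form $2^{-i}$ such that
\[
m_k:=\int_{b_k<|z|\le b_{k-1}}|z|\,F(dz)\ge1/\eta_k .
\]
Such a number exists because $a=\infty$, whereas $\int_{b<|z|\le1}|z|\,F(dz)\le1/b$ for $b>0$. The processes $b_k$ and $m_k$ are predictable, and $m_k$ is finite. Define
\[
\varphi_k(t,z)=\frac{\operatorname{sign}z}{m_k(t)}\,\one\{b_k(t)<|z|\le b_{k-1}(t)\}.
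\]
The $\varphi_k$ have disjoint supports, and
\[
|\varphi_k|\le\eta_k,\qquad z\varphi_k\ge0,\qquad\int z\varphi_k\,F(dz)=1,\qquad c_k:=\int\varphi_k^2\,F(dz)<\infty .
\]

The measure $\PP\otimes\one_{\{A'\le1\}}dA'$ is finite and nonzero. Choose constants $C_k\ge1$ such that $\{c_k>C_k\}$ carries at most a fraction $2^{-k-1}$ of its mass. Set
\[
\Gamma=\Gamma_0\cap\{A'\le1\}\cap\bigcap_k\{c_k\le C_k\},\qquad A=\one_\Gamma\cdot A^0,\qquad Z^k=(\one_\Gamma\varphi_k)*(\mu-\nu).
\]
Then $A_1\le1$ and $\PP(A_1>0)>0$. Since $\Gamma\subset J^c$, we have
\[
\Delta Z^k_t=\one_\Gamma\varphi_k(t,\Delta X_t),\qquad d\langle Z^k\rangle=c_k\,dA,\qquad[Z^k,M]=(\one_\Gamma\,z\varphi_k)*\mu .
\]
The last process is nondecreasing and has compensator $A$. This proves (i)--(iii).

Finally, let $X$ be a L\'evy process of infinite variation. If its Gaussian variance $\sigma^2$ is positive, take $A_t=t$, $Z^k=X^c/\sigma^2$ and $C_k=1\vee\sigma^{-2}$. Otherwise its L\'evy measure $F$ satisfies $\int_{|z|\le1}|z|\,F(dz)=\infty$. Define $\varphi_k$ from this $F$ as above, and take $A_t=t$, $Z^k=\varphi_k*(\mu-\nu)$ and $C_k=1\vee c_k$. \qed

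\end{document}
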